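\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\reff}{\mathsf R_{\mathrm{eff}}}

\title{On roughly transitive planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a graph roughly transitive if every vertex can be moved to every other by a
quasi-isometry whose constants do not depend on the two vertices. A transitive graph of
polynomial growth has an integer degree of growth, and this degree is at most two if the
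graph is planar. We show that both facts fail for roughly transitive graphs. For every
real $d$ in an interval $(2,d_0)$, there is a roughly transitive triangulation of the plane
with uniform polynomial growth of degree $d$. It is not quasi-isometric to any homogeneous
space, which answers a question of Benjamini (2013).

A scaling limit gives a geodesic metric on $\R^2$ that is bi-Lipschitz homogeneous and has
Hausdorff dimension $d$. Thus a bi-Lipschitz homogeneous geodesic surface need not be locally
bi-Lipschitz to the Euclidean plane, settling a problem studied by Le Donne (2011).
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Say that a map $\pi:X\to X'$ between metric spaces is a {\em $C$-rough isometry} if its image
is $C$-dense and
\[
  C^{-1}d_X(x,y)-C\le d_{X'}(\pi(x),\pi(y))\le C\,d_X(x,y)+C\qquad\forall x,y\in X.
\]
Say that a graph $G$ is {\em roughly transitive} if there is a $C$ such that, for any two
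vertices $x,y$, some $C$-rough isometry of $G$ to itself sends $x$ to $y$. The graph has
{\em uniform polynomial growth of degree $d$} if every ball of radius $r\ge1$ has
cardinality comparable to $r^d$.

Uniform growth is a weak form of homogeneity: all vertices look alike as far as volume is
concerned. Benjamini and Papasoglu \cite{BP11} showed that for planar graphs it forces small
annular separators, and it was expected to force a good deal more. Ebrahimnejad and Lee
\cite{EL20} refuted several of these expectations. In particular, they found transient planar
graphs of uniform growth of every rational degree $d>2$, contradicting a conjecture of
Benjamini. Their graphs are duals of self-similar rectangle tilings, in which different
columns have very different geometry.

At the other extreme are transitive graphs. By the theorems of Gromov \cite{Gro81} and
Trofimov \cite{Tro85}, a transitive graph of polynomial growth is roughly isometric to a
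nilpotent group. Its degree of growth is therefore an integer, and in the planar case it is at
most two.

Rough transitivity is the large-scale version of transitivity, and several theorems extend to
it. Candellero and Teixeira \cite{CT18} showed that roughly transitive graphs of polynomial
growth and isoperimetric dimension greater than one have a percolation phase transition. Elek
and Tardos \cite{ET00} showed that amenable roughly transitive graphs have no non-constant
harmonic Dirichlet functions. Transient planar graphs of bounded degree always have such
functions \cite{BS96}, so Benjamini's recurrence conjecture is {\em true} for roughly transitive
graphs. One might hope that all of the exotic behavior disappears in this class. Indeed,
Benjamini \cite[Ch.~2]{Ben13} asked whether there is any roughly transitive graph, planar or
not, that fails to be roughly isometric to a space with a transitive isometry group.

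\begin{theorem}\label{thm:graph}
There is a number $d_0>2$ such that for every real $d\in(2,d_0)$, there is a roughly
transitive triangulation of the plane with uniform polynomial growth of degree $d$. It is not
roughly isometric to any metric space with a transitive isometry group.
\end{theorem}

Thus Gromov's theorem has no analog for roughly transitive graphs, even among triangulations
of the plane. (Triangulations with uniform growth of degree less than two are roughly
isometric to trees \cite{BG21}.) Our $d_0$ is very close to $2$, and we do not know whether all
$d>2$ occur for planar graphs. If planarity is dropped, then every sufficiently large real
degree occurs; see Remark~\ref{rem:products}.

There is a parallel question in metric geometry. A metric space is {\em uniformly bi-Lipschitz
homogeneous} if there is a $\Lambda$ such that any point can be sent to any other by a
$\Lambda$-bi-Lipschitz homeomorphism. Snowflake curves have this property (see \cite{Bis01}),
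but they are far from geodesic. An isometrically homogeneous geodesic surface is a Finsler
surface \cite{Ber88}. Le Donne \cite{LD11a,LD11b} studied whether a bi-Lipschitz homogeneous
geodesic surface must be locally bi-Lipschitz to the Euclidean plane. He obtained rigidity under
smoothness assumptions on the maps, and proved in general that such a surface is locally
doubling. To our knowledge, it has remained open whether its Hausdorff dimension must be two.

\begin{theorem}\label{thm:surface}
For every $d\in(2,d_0)$, there is a complete geodesic metric on $\R^2$, inducing the usual
topology, that is uniformly bi-Lipschitz homogeneous and Ahlfors $d$-regular. In particular,
every non-empty open set has Hausdorff dimension $d$.
\end{theorem}

In a different direction, Eriksson-Bique and Le Donne \cite{ELD26} recently constructed
metrics of non-integer dimension that support a Poincar\'e inequality on manifolds of
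dimension at least three.

\medskip\noindent{\bf Annular resistances.}
In some of the examples of \cite{EL20}, the effective resistance across an annulus decays
polynomially in its radius. This does not happen here.

\begin{theorem}\label{thm:resist}
The graphs $G$ of Theorem~\ref{thm:graph} satisfy, for some $c>0$,
\[
  \reff^G\left(B_G(x,R)\leftrightarrow V(G)\setminus B_G(x,2R)\right)\ge c
  \qquad\forall x\in V(G),\ R\ge1.
\]
\end{theorem}

Consequently the bottom Dirichlet eigenvalue of a ball of radius $R$ is $O(R^{-d})$. For a
transitive graph of polynomial growth, it has order $R^{-2}$.

\medskip\noindent{\bf Constructing the symmetries.}
As in \cite{EL20}, our graphs are duals of self-similar tilings, and their growth is easy to
compute. The difficulty is to find enough rough isometries. The small-scale pattern of the
tiling is preserved by dyadic affine maps that either preserve or interchange the two
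coordinate directions. These look too rigid to be glued into anything interesting. However,
Kleiner, M\"uller, Sz\'ekelyhidi, and Xie \cite{KMSX24} showed that a bi-Lipschitz map of the plane
whose derivative almost everywhere preserves or interchanges the axes need not be a product
map.

We exploit the same flexibility, by a version of convex integration \cite{Nas54,MS03}. Those
results do not apply directly, because we have only a discrete set of linear maps, and because
the metric changes at every scale. We must also control the map at every point, not merely
almost everywhere. The construction is carried out from scratch in
Section~\ref{sec:transitive}.

\subsection{Preliminaries}

We write $B_G(x,r)$ for the closed ball in the path metric of a graph $G$, and refer to
\cite[Ch.~2]{LP16} for effective resistance. A metric space is {\em Ahlfors $d$-regular} if it
carries a measure giving mass comparable to $r^d$ to every ball of radius $r$.

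The notations $A\lesssim B$ and $A=O(B)$ involve absolute constants, and $A\asymp B$ means
$A\lesssim B\lesssim A$. Two positive numbers {\em agree within a factor $C$} if their ratio
lies in $[1/C,C]$. A {\em dyadic square of level $l\in\Z$} is a set $Q=z_Q+2^{-l}[0,1]^2$ with
$z_Q\in2^{-l}\Z^2$, and $3Q$ is the concentric square of three times the side length.

\section{A planar graph of uniform polynomial growth}

\subsection{Tilings and dual graphs}

Fix a smooth, even, $1$-periodic function $\psi:\R\to[0,1]$ with $\psi(0)=0$ and
$\int_0^1\psi=3/4$, and put $\Psi(x,y):=\psi(x)+\psi(y)$. Fix also a smooth non-decreasing
function $\vartheta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Given a small
$\e>0$ and a cutoff $l_0\in\Z\cup\{-\infty\}$, define
\[
  h(z,s):=s-\e\sum_{l\ge l_0}\vartheta(s-l)\,\Psi(2^lz),\qquad z\in\R^2,\ s\in\R.
\]
The sum converges because $\Psi(2^lz)\lesssim2^l|z|$. We have
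$1-O(\e)\le\partial_sh\le1$, and the first two derivatives of $h$ in $z$ are $O(\e2^s)$ and
$O(\e4^s)$. For a {\em time} $t\in\R$, define $\sigma_t(z)$ and $\rho_t(z)$ by
\[
  h(z,\sigma_t(z))=t,\qquad \rho_t(z):=2^{-\sigma_t(z)}.
\]
One should think of $\rho_t(z)$ as the size of the tile containing $z$ at time $t$. Let $\dist_t$
be the distance function of the Riemannian metric $|dz|/\rho_t(z)$.

Implicit differentiation gives
\begin{gather}
  t'-t\le\sigma_{t'}(z)-\sigma_t(z)\le(1+O(\e))(t'-t),\qquad t'\ge t,\label{eq:time}\\
  |\nabla\sigma_t|\lesssim\e/\rho_t,\qquad |D^2\sigma_t|\lesssim\e/\rho_t^2.\label{eq:deriv}
\end{gather}
In particular, $\rho_t$ is $O(\e)$-Lipschitz, $\dist_t$ is complete, and
\begin{equation}\label{eq:slow}
  |\sigma_t(z)-\sigma_t(z')|\lesssim\e\,\dist_t(z,z'),\qquad
  \dist_{t+n}\ge2^n\dist_t\quad(n\ge0).
\end{equation}
All of these objects are invariant under signed permutations of the coordinates.

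In this section we take $l_0=-\infty$, and we write $\hat h,\hat\sigma_t,\hat\rho_t$ for the
$\Z^2$-periodic versions with $l_0=0$. For a dyadic square $Q$ of level $l$, put
$h(Q):=h(z_Q,l)$. Then $h(z,l)=h(Q)+O(\e)$ for $z\in3Q$, so passing from a square to one of its
children increases $h$ by $1+O(\e)$.

The maximal dyadic squares with $h(Q)\ge0$ tile the plane. Each has side length $\asymp\rho_0(z)$
at each of its points $z$, so tiles that touch have comparable sizes. Join two tiles when they
share a segment. Wherever four tiles meet at a point, also join one of the two diagonal pairs.
The resulting graph $G_\e$ is a triangulation of the plane with bounded degrees. Every tile has
$\dist_0$-diameter and area $\asymp1$, and every unit ball meets $O(1)$ tiles. Hence $G_\e$ is
roughly isometric to $(\R^2,\dist_0)$, with comparable volumes.

The main work of the paper is the following statement, proved in
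Section~\ref{sec:transitive}.

\begin{theorem}\label{thm:main}
There are constants $\e_0>0$ and $\Lambda\ge1$ such that for every $\e\in(0,\e_0]$ and all
$z_1,z_2\in\R^2$, there is a $\Lambda$-bi-Lipschitz homeomorphism $\f$ of $(\R^2,\dist_0)$ with
$\dist_0(\f(z_1),z_2)\le1$. In particular, $G_\e$ is roughly transitive.
\end{theorem}

Uniform growth is established in Corollary~\ref{cor:growth}, and the last assertion of
Theorem~\ref{thm:graph} in Section~\ref{sec:limit}.

\subsection{Volume growth}

Let $Q$ be a dyadic square of level $l$ and write $z=z_Q+2^{-l}\zeta$ with $\zeta\in[-1,2]^2$.
Splitting the sum that defines $h$ at level $l$ gives
$h(z,l+s)=h(Q)+\hat h(\zeta,s)+O(\e)$ for $s\ge0$. Therefore
\begin{equation}\label{eq:selfsim}
  \rho_t(z)\asymp2^{-l}\hat\rho_{t-h(Q)}(\zeta),\qquad t\ge h(Q).
\end{equation}
The same holds with $\hat\rho_t$ and $\hat h(Q)$ in place of $\rho_t$ and $h(Q)$ when $l\ge0$.
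For $t\ge0$, define
\[
  I_1(t):=\int_0^1\frac{dx}{\hat\rho_t(x,0)},\qquad
  I_2(t):=\int_{[0,1]^2}\frac{dz}{\hat\rho_t(z)^2}.
\]

\begin{lemma}\label{lem:exponents}
There are numbers $\gamma_1,\gamma_2$, depending continuously on $\e$, such that
$I_j(t)\asymp2^{\gamma_jt}$ for $j=1,2$. Moreover,
\[
  1\le\gamma_1\le\frac1{1-\e},\qquad \frac2{1-5\e/4}\le\gamma_2\le\frac2{1-2\e}.
\]
\end{lemma}

\begin{proof}
Tile $[0,1]^2$ by its maximal dyadic subsquares with $\hat h(Q)\ge t$. There are $\asymp I_2(t)$ of
them, and $\asymp I_1(t)$ of them lie along the bottom edge. Applying \eqref{eq:selfsim} to each one
gives $I_j(t+t')\asymp I_j(t)I_j(t')$. Hence there is a $\gamma_j$ with
$|\log_2I_j(t)-\gamma_jt|\lesssim1$. As the error is uniform in $\e$, the number $\gamma_j$ is a
uniform limit of continuous functions of $\e$.

We have $s\ge\hat h(z,s)\ge s-2\e(s+1)$ everywhere, and $\hat h(z,s)\ge s-\e(s+1)$ on the $x$-axis.
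This gives three of the four bounds. For the remaining one, take an integer $s$. The sum
$\sum_{0\le l<s}\Psi(2^lz)$ is at most $2s$ and has mean $3s/2$, so it is at least $5s/4$ on a third
of the unit square. There $\hat\sigma_t\ge s$ for $t=(1-5\e/4)s$, and thus $I_2(t)\ge4^s/3$.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $Q$ be a dyadic square with $h(Q)\le t$, and put $u:=t-h(Q)$. In the metric $\dist_t$, both $Q$
and $3Q$ have area $\asymp2^{\gamma_2u}$, and
\[
  \diam(3Q)\lesssim2^{\gamma_1u}\lesssim\dist_t(Q,\R^2\setminus3Q).
\]
\end{lemma}

\begin{proof}
The area estimate follows from \eqref{eq:selfsim}. So does the fact that each side of $Q$ has length
$\asymp I_1(u)$. Given $z\in Q$, take the nested dyadic squares $Q=Q_0\supset Q_1\supset\cdots$
containing $z$, and stop at the first one with $h(Q_k)\ge t$. The last square has diameter $O(1)$.
Consecutive squares have intersecting boundaries, and the lengths of these boundaries decay
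geometrically. Hence $\diam(Q)\lesssim2^{\gamma_1u}$, and the same applies to the other eight squares
of $3Q$.

A path from $Q$ to the complement of $3Q$ has an initial part in $3Q$ whose projection to one of the
axes, in the coordinates $\zeta$, covers a unit interval. Since $\psi\ge0=\psi(0)$, we have
$\hat\rho_u(x,y)\le\min\{\hat\rho_u(x,0),\hat\rho_u(0,y)\}$. So the path has length $\gtrsim I_1(u)$.
\end{proof}

\begin{corollary}\label{cor:growth}
The graph $G_\e$ has uniform polynomial growth of degree $d(\e):=\gamma_2/\gamma_1$. As $\e$ ranges over
$(0,\e_0]$, the degree takes every value in some interval $(2,d_0)$.
\end{corollary}

\begin{proof}
Let $r$ be large. By Lemma~\ref{lem:squares}, a $\dist_0$-ball of radius $r$ contains a square $Q$ and
is contained in a square $3Q'$, where $2^{-\gamma_1h(Q)}\asymp2^{-\gamma_1h(Q')}\asymp r$. So its area is
$\asymp r^{d(\e)}$. By Lemma~\ref{lem:exponents}, $d(\e)$ is continuous, exceeds $2$, and tends to $2$ as
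$\e\to0$.
\end{proof}

\begin{remark}[Larger degrees]\label{rem:products}
Cartesian products preserve rough transitivity and add degrees of growth. Products of $k$ of our graphs
therefore realize every degree in $(2k,d_0k)$, and these intervals cover all large real numbers.
\end{remark}

\subsection{Effective resistances}

\begin{proof}[Proof of Theorem~\ref{thm:resist}]
As the degrees are bounded, we may assume that $R$ is large. Consider a dyadic square $Q$ of level $l$
with $h(Q)\le0$. Take an $O(2^l)$-Lipschitz function that is $1$ on $Q$ and $0$ outside $3Q$, and evaluate
it at the centers of the tiles. The tiles near $3Q$ have side length $O(2^{-l})$ and total Euclidean area
$O(4^{-l})$, so the resulting function on $G_\e$ has energy $O(1)$.

By Lemma~\ref{lem:squares} and uniform growth, the tiles of $B_G(x,R)$ can be covered by $O(1)$ such squares
$Q$, chosen so small that every tile meeting $3Q$ belongs to $B_G(x,2R)$. The maximum of the corresponding
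functions is $1$ on $B_G(x,R)$, vanishes outside $B_G(x,2R)$, and has energy $O(1)$.
\end{proof}

\subsection{The scaling limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Since $h(2z,s-1)=h(z,s)-1$, the map $z\mapsto2^kz$ is an isometry from $\dist_k$ to $\dist_0$. Put
$D_k:=2^{-\gamma_1k}\dist_k$. For a fixed dyadic square $Q$ and all large $k$, Lemma~\ref{lem:squares} shows
that the $D_k$-diameter of $3Q$ and the $D_k$-distance from $Q$ to $\R^2\setminus3Q$ are both
$\asymp2^{-\gamma_1h(Q)}$. It also shows that the measure $2^{-\gamma_2k}\rho_k^{-2}\,dz$ gives mass
$\asymp2^{-\gamma_2h(Q)}$ to $Q$ and to $3Q$.

Along a subsequence, $D_k$ therefore converges locally uniformly to a metric $D$, the measures converge
weakly, and the limits obey the same estimates. Thus $D$ is proper, induces the usual topology, and is Ahlfors
$d(\e)$-regular. It is geodesic because midpoints pass to the limit. Finally, Theorem~\ref{thm:main} provides
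$\Lambda$-bi-Lipschitz homeomorphisms of $(\R^2,D_k)$ sending $z_1$ to within $2^{-\gamma_1k}$ of $z_2$. A further
subsequence converges to a $\Lambda$-bi-Lipschitz homeomorphism of $(\R^2,D)$ that sends $z_1$ to $z_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Given Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}, only the last assertion remains. Suppose that $G_\e$
is roughly isometric to a space $Z$ with a transitive isometry group. Rescale $Z$ by $2^{-\gamma_1k}$ and take an
ultralimit along the subsequence above. The result has a transitive isometry group and is bi-Lipschitz to
$(\R^2,D)$. Both properties persist when we pass to the induced length metric.

By Berestovskii's theorem \cite{Ber88}, a locally compact, locally contractible length space with a transitive
isometry group is a homogeneous manifold with an invariant sub-Finsler metric. On a surface, an invariant
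bracket-generating distribution is the whole tangent bundle. So the metric is Finsler and has Hausdorff dimension
$2$, contradicting $d(\e)>2$.
\end{proof}

\section{Rough transitivity}\label{sec:transitive}

From now on the cutoff $l_0$ is finite, so that $\rho_t$ is constant at the time $t=l_0$.

\begin{theorem}\label{thm:finite}
There are constants $\e_0>0$, $\Lambda\ge1$, and an integer $n\ge1$ with the following property. For all
$\e\le\e_0$, all $l_0\in\Z$, all times $t=l_0+kn$ with $k\in\{0,1,\dots\}$, and all $z_1,z_2\in\R^2$, there is a
$\Lambda$-bi-Lipschitz homeomorphism $\f$ of $(\R^2,\dist_t)$ with $\dist_t(\f(z_1),z_2)\le1$.
\end{theorem}

To see that this yields Theorem~\ref{thm:main}, take $l_0=-kn$ and let $k\to\infty$. The functions $\rho_0$ are
uniformly Lipschitz and converge locally uniformly to their version with $l_0=-\infty$. So the Arzel\`a--Ascoli
theorem applies to the maps $\f$ and to their inverses.

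For a map $\f:\R^2\to\R^2$, define its {\em normalized derivative at time $t$} by
\[
  Y(z):=\theta_t(z)\,D\f(z),\qquad\text{where}\quad\theta_t(z):=\frac{\rho_t(z)}{\rho_t(\f(z))}.
\]
Our task is to keep $Y$ and $Y^{-1}$ bounded. For a fixed map, $\theta_t$ drifts slowly as $t$ increases. We will
counter the drift by opening thin {\em cracks}, which absorb the excess stretching. On a crack the map will be dyadic
affine, and there the drift stops for good.

\subsection{Dyadic maps}

\begin{lemma}\label{lem:dyadic}
Let $N\ge1$ and $i,j,p,q$ be integers with $|p|,|q|\le N$, and let $u,v\in2^{-N}\Z$. Suppose that $z=(x,y)$ and
$z'=(x',y')$ satisfy
\[
  2^jx'=2^{p}\,2^ix+u,\qquad 2^jy'=-2^{q}\,2^iy+v.
\]
If $t\ge l_0$ and $|\sigma_t(z)-i|,\,|\sigma_t(z')-j|\le N$, then
\[
  \frac{\rho_{t'}(z)}{\rho_{t'}(z')}=2^{O(\e N)}\,\frac{\rho_t(z)}{\rho_t(z')}\qquad\forall t'\ge t.
\]
\end{lemma}

\begin{proof}
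For $l\ge N$ we have $\psi(2^{j+l}x')=\psi(2^{i+l+p}x)$ and $\psi(2^{j+l}y')=\psi(2^{i+l+q}y)$. Hence for every
$s\ge0$,
\[
  \sum_{0\le l<s}\Psi(2^{i+l}z)=\sum_{0\le l<s}\Psi(2^{j+l}z')+O(N).
\]
It follows that $h(z,\sigma_t(z)+s)=h(z',\sigma_t(z')+s)+O(\e N)$. Since $\partial_sh\ge1/2$, the increments
$\sigma_{t'}-\sigma_t$ at $z$ and at $z'$ differ by $O(\e N)$.
\end{proof}

The point is that the error does not grow with $t'$.

\subsection{An orthant of matrices}

Let $\cO$ be the set of matrices
\[
  X=\begin{pmatrix}a_1&a_2\\a_3&-a_4\end{pmatrix},\qquad a_1,a_2,a_3,a_4>0.
\]
We refer to the positive numbers $a_i$ as the {\em entries} of $X$. Put $\Delta:=a_1a_4+a_2a_3=|\det X|$. The inverse
$X^{-1}$ also lies in $\cO$, with entries $(a_4,a_2,a_3,a_1)/\Delta$. Multiplying on both sides by signed permutation
matrices, one can rearrange the entries as $(a_3,a_4,a_1,a_2)$ or as $(a_2,a_1,a_4,a_3)$. Thus any entry can be
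brought to the first position. We measure distortion by
\[
  \Phi(X):=\log\frac{a_1a_2a_3a_4}{m^4}\ge0,\qquad\text{where}\quad m:=\min\{a_1,a_2,a_3,a_4,\Delta,1\}.
\]
Define also eight {\em margins}, four {\em direct} and four {\em inverse}:
\[
  \mu_i^+(X):=\log\frac{\min\{a_i,\Delta\}}m,\qquad \mu_i^-(X):=\log\frac{\min\{a_i,1\}}m,\qquad i=1,2,3,4.
\]

\begin{lemma}\label{lem:potential}
The following hold for $X\in\cO$.
\begin{enumerate}[label=(\alph*)]
\item $\Phi(X^{-1})=\Phi(X)$, and the inverse margins of $X$ are the direct margins of $X^{-1}$.
\item All entries lie in $[e^{-\Phi(X)}/2,\,e^{\Phi(X)}]$.
\item Some margin is at least $\Phi(X)/8$.
\item Suppose that $0\le g\le\mu_i^+(X)$. Multiplying $a_i$ by $e^{-g}$ decreases $\Phi$ by exactly $g$, and changes
each margin by at most $g$.
\item If the entries of $X'\in\cO$ agree with those of $X$ within a factor $C$, then $\Phi$ and the margins differ by
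at most $12\log C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inversion divides the six numbers defining $m$ by $\Delta$, exchanging the last two and exchanging $a_1$ with $a_4$.
This gives (a). For (b), write $\Phi=\Phi(X)$. We have $a_i\le e^\Phi m\le e^\Phi$ and $m\le\Delta\le2e^\Phi m^2$.
For (c), the largest entry satisfies $a_i\ge e^{\Phi/4}m$, and then
$\max\{1,\Delta\}^2\ge\Delta\ge a_im\ge e^{\Phi/4}m^2$. In (d), both $a_i$ and $\Delta$ decrease by a factor of at most
$e^g$, so $m$ is unchanged. In (e), each of the six numbers changes by a factor of at most $C^2$.
\end{proof}

Let $\cO_L$ be the set of matrices in the closure of $\cO$ with all $a_i\le L$ and $\Delta\ge1/L$. The next lemma
spares us from checking that our maps are homeomorphisms.

\begin{lemma}\label{lem:homeo}
If $\f:\R^2\to\R^2$ is locally Lipschitz and $\theta_tD\f\in\cO_L$ almost everywhere, then $\f$ is a bi-Lipschitz
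homeomorphism of $(\R^2,\dist_t)$, with a constant depending only on $L$.
\end{lemma}

\begin{proof}
On a Euclidean disk, $\theta_t$ is bounded above and below. So there is a $c>0$ such that almost everywhere on the disk,
$D\f$ has either $a_1,a_4\ge c$ or $a_2,a_3\ge c$. Every matrix in the closed convex hull of these values has
$\Delta\ge c^2/4$. For $z,z'$ in the disk, $\f(z)-\f(z')=X(z-z')$ for some $X$ in this hull. Hence $\f$ is injective and
locally bi-Lipschitz, and its image is open.

The normalized derivative and its inverse are bounded in terms of $L$, so $\f$ distorts $\dist_t$-lengths by a bounded
factor. Since $\dist_t$ is complete, segments can be lifted, and $\f$ is onto.
\end{proof}

Our basic operation shrinks the first entry of the derivative by a prescribed factor $\kappa$ outside a set of cracks. It
is essential that the constants $4$ and $5$ below do not depend on $\kappa$ or $M$, and that the gain is felt on a whole
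neighborhood of the cracks. Distances in this lemma are Euclidean.

\begin{lemma}\label{lem:crack}
For all $\kappa,\delta\in(0,1)$ and $M\ge1$, there are $w\in(0,\delta/10)$ and $L\ge1$, and then for every $\eta>0$ there is
an integer $N\ge1$, such that the following holds.

Let $E\subseteq\R^2$ be closed, let $V$ be its open $\delta$-neighborhood, and let $z_*\in\R^2$. Suppose that $\f:V\to\R^2$ is
$C^2$, that $|D^2\f|\le M$, and that $D\f\in\cO$ has entries $a_i\in[1/M,M]$. Then there are a locally Lipschitz map
$\tilde\f:V\to\R^2$, a closed set $K$ within distance $\delta/2$ of $E$, and a function $\nu:V\to[\kappa,1]$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|\tilde\f-\f|\le\delta^2$. At distance more than $\delta/2$ from $E$, we have $\tilde\f=\f$ and $\nu=1$.
\item Almost everywhere outside $K$, we have $D\tilde\f\in\cO$, with entries that agree with $(\nu a_1,a_2,a_3,a_4)$ within a
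factor $4$. Moreover, $\nu=\kappa$ within distance $\delta/20$ of $E$ and within distance $w$ of $K$.
\item Consider two points outside $K$ and outside a fixed null set, within distance $w$ of each other and within $3\delta/4$ of
$E$. The entries of $D\tilde\f$ at these points agree within a factor $5$.
\item For every $(x,y)\in K$, we have $\tilde\f(x,y)=(2^px+u,\,-2^qy+v)$ for some integers $p,q$ with $2^p,2^q\in[1/L,L]$ and
some $u,v\in2^{-N}\Z$.
\item The distance from $z_*$ to $K$ is at least $w$. If $z_*\in V$, then $|\tilde\f(z_*)-\f(z_*)|\le\eta$.
\end{enumerate}
\end{lemma}

We postpone the proof to Section~\ref{sec:cracks}. There are only countably many affine maps in (d), so $D\tilde\f$ equals the
corresponding diagonal matrix almost everywhere on $K$.

\subsection{The inductive step}

Let $C_0\ge1$ be the absolute constant of Lemma~\ref{lem:step} below, and set
\[
  J:=512,\qquad T:=(J+2)C_0,\qquad \kappa:=e^{-T},\qquad \Phi_0:=8(3T+JC_0),\qquad \Phi_*:=\Phi_0+JC_0+T.
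\]
The remaining constants are chosen in the order
\[
  r,\quad M,\quad \delta,\quad (w,L),\quad (L_1,\Lambda),\quad n,\quad \eta,\quad N,\quad \e_0,
\]
each depending only on the earlier ones. We write $o(1)$ for a quantity that tends to $0$ with $\e$ when all the other constants
are fixed. For instance, by \eqref{eq:time} and \eqref{eq:slow}, $\rho_{t+n}=(1+o(1))2^{-n}\rho_t$, and $\rho_t$ is constant up to a
factor $1+o(1)$ on $\dist_t$-balls of bounded radius.

Put $t_k:=l_0+kn$. We construct homeomorphisms $\f_k$ and closed {\em frozen sets} $F_0\subseteq F_1\subseteq\cdots$. Write $Y_k$ for the
normalized derivative of $\f_k$ at time $t_k$. With $(\f,F,Y,t)=(\f_k,F_k,Y_k,t_k)$, the inductive hypotheses are as follows.
\begin{enumerate}[label=(H\arabic*)]
\item Almost everywhere outside $F$, we have $Y\in\cO$ and $\Phi(Y)\le\Phi_*$.
\item For all $z,z'$ outside $F$ and outside a fixed null set, if $\dist_t(z,z')\le1$, then the entries of $D\f(z)$ and $D\f(z')$ agree
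within a factor $300$. If moreover $\dist_t(z,F)\le2$, they agree within a factor $200$.
\item For every $z\in F$, the numbers $\theta_{t'}(z)$ with $t'\ge t$ agree with each other within a factor $2$. For almost every
$z\in F$, we have $\theta_{t'}(z)D\f(z)\in\cO_{L_1}$ for all $t'\ge t$.
\item $\dist_t(z_1,F)\ge10$ and $\dist_t(\f(z_1),z_2)\le r$.
\end{enumerate}
We take $L_1$ large in terms of $\Phi_*$ and $L$. By Lemmas~\ref{lem:potential}(b) and~\ref{lem:homeo}, (H1) and (H3) then make $\f_k$ a
$\Lambda$-bi-Lipschitz homeomorphism of $(\R^2,\dist_{t_k})$. So Theorem~\ref{thm:finite} will follow once the induction is complete.

To start, take $F_0:=\emptyset$ and $\f_0(z):=z_2+\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)(z-z_1)$, for which
$\Phi(Y_0)=0$. Now assume that (H1)--(H4) hold for $(\f,F)=(\f_k,F_k)$ at time $t=t_k$. Step $k$ has two parts.

\subsubsection{Smoothing}

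Fix a smooth probability density $\phi$ supported on the unit disk, and put
\[
  \f^r(z):=\int\f(z+r\rho_t(z)v)\,\phi(v)\,dv.
\]
Suppose that $\dist_t(z,F)\ge1/8$. Then $\theta_tD\f^r(z)$ is, up to an error $O(re^{\Phi_*})$, an average of values of $Y$ at points
outside $F$ within distance $2r$ of $z$. Differentiating the kernel and using \eqref{eq:deriv} gives
$\rho_t\theta_t|D^2\f^r|\lesssim e^{\Phi_*}/r$ at $z$.

Let $\chi_0$ be the function of $\dist_t(\cdot,F)$ that equals $0$ up to $1/4$, equals $1$ from $1/2$ on, and is linear in between. Let
$\chi_1$ be a standard smooth bump of Euclidean radius $\rho_t(z_1)$ with $\chi_1(z_1)=1$. Define
\[
  \f':=\f+\chi_0\,(\f^r-\f)+\chi_1\,(z_2-\f^r(z_1)).
\]
By (H4), $\f'(z_1)=z_2$, and $\f'=\f$ within distance $1/4$ of $F$. The terms of $\theta_tD\f'$ in which the derivative falls on $\chi_0$ or
$\chi_1$ are $O(re^{\Phi_*})$. So if $r$ is small in terms of $\Phi_*$, then almost everywhere outside $F$,
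\begin{equation}\label{eq:smooth}
  D\f'=(1-\chi_0)D\f+\chi_0D\f^r\quad\text{up to a relative error of one percent in each entry.}
\end{equation}
By (H2), the entries of $D\f'$ agree with those of $D\f$ within a factor $400$. Lemma~\ref{lem:homeo} shows that $\f'$ is a bi-Lipschitz
homeomorphism. It is smooth where $\dist_t(\cdot,F)>1/2$. Let $Y'$ be its normalized derivative at time $t$.

\subsubsection{Cracking}

A {\em label} consists of one of the eight margins together with two residues modulo $8$. There are $J$ labels, and the steps run through
them cyclically. Let $\mu$ be the margin assigned to step $k$. For all integers $i,j$ such that $i-t$ and $j-t$ have the assigned residues,
define
\[
  E_{ij}:=\left\{z:\ \dist_t(z,F)\ge1,\ \ |\sigma_t(z)-i|\le2,\ \ |\sigma_t(\f'(z))-j|\le2,\ \ \mu(Y'(z))\ge2T\right\}.
\]
By \eqref{eq:slow}, these sets are at mutual distance at least $10$ when $\e$ is small. We work near each of them separately.

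Rescale the domain by $2^i$ and the range by $2^j$. Within $\dist_t$-distance $1/4$ of $E_{ij}$, the rescaled derivative is $Y'$ times a
scalar in $[2^{-5},2^5]$. On this region and its image, the rescaled map and its inverse satisfy the derivative bounds of
Lemma~\ref{lem:crack}, with an $M$ depending only on $\Phi_*$ and $r$. Take $\delta$ very small in terms of $M$. Then the $\delta$-neighborhood of
$E_{ij}$ and the preimage of the $\delta$-neighborhood of $\f'(E_{ij})$ both lie in this region. Furthermore, the entries of $Y'$ and $Y'^{-1}$ vary
by less than one percent over distances $O(M\delta)$. In particular, $\mu(Y')\ge T$ on both of these neighborhoods.

If $\mu$ is a direct margin, use signed permutations to bring the corresponding entry to the first position. Then apply
Lemma~\ref{lem:crack} to $\f'$, with $E=E_{ij}$ and $z_*=z_1$. If $\mu$ is an inverse margin, do the same for $\f'^{-1}$, with $E=\f'(E_{ij})$ and
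$z_*=z_2$. In both cases Lemma~\ref{lem:homeo} shows that the modified map is a bi-Lipschitz homeomorphism, with a constant that we may take
to be $\Lambda$. This defines $\f_{k+1}$ in the first case, and $\f_{k+1}^{-1}$ in the second.

Let $F_{k+1}$ be the union of $F_k$ and the sets $K$, transported to the domain by $\f_{k+1}^{-1}$ in the second case. Define the {\em gain}
$g_k(z)\in[0,T]$ to be $\log(1/\nu)$, evaluated at $z$ in the first case and at $\f_{k+1}(z)$ in the second. It is $0$ away from the modifications.

\begin{lemma}\label{lem:step}
The pair $(\f_{k+1},F_{k+1})$ satisfies (H2)--(H4) at time $t_{k+1}$, and $\dist_{t_k}(\f_{k+1}(z),\f_k(z))\le2$ for all $z$. There is an absolute
constant $C_0\geq 100$ such that for almost every $z\notin F_{k+1}$:
\begin{enumerate}[label=(\roman*)]
\item $Y_{k+1}(z)\in\cO$ and $\Phi(Y_{k+1}(z))\le\Phi(Y_k(z))-g_k(z)+C_0$. The margins of $Y_k(z)$ differ from those of $Y'(z)$ by at most $C_0$, and from
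those of $Y_{k+1}(z)$ by at most $g_k(z)+C_0$.
\item If $z$ lies in one of the sets $E_{ij}$, or if $\dist_{t_{k+1}}(z,F_{k+1}\setminus F_k)<1$, then $g_k(z)=T$.
\item If $\dist_{t_k}(z,F_k)<1/4$, then $\f_{k+1}=\f_k$ near $z$, and $g_k(z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The displacement bound and (iii) are clear from the construction. The small change of the map, together with the passage from $t_k$ to $t_{k+1}$,
multiplies $\theta$ by $1+o(1)$. Smoothing changes the entries by a factor of at most $400$. For a direct margin, cracking multiplies one entry by
$e^{-g_k}$ and then perturbs all entries by a factor of at most $4$. Since $g_k\le T\le\mu(Y')$ wherever $g_k>0$, claim (i) follows from
Lemma~\ref{lem:potential}(d,e).

For an inverse margin, we argue in the same way with the inverse matrices and use Lemma~\ref{lem:potential}(a). The only difference is that
$D\f'^{-1}$ is evaluated at $\f_{k+1}(z)$ instead of $\f'(z)$. In rescaled coordinates these points are within $O(M\delta^2)$ of each other, by
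Lemma~\ref{lem:crack}(a), so this costs only one percent. The same distance bound is less than $\delta/20$, so $g_k=T$ on $E_{ij}$ in both cases. The
other half of (ii) follows from Lemma~\ref{lem:crack}(b), provided that $2^{-n}$ is small compared with $w/\Lambda$.

For (H4), use Lemma~\ref{lem:crack}(e), taking $n$ large and then $\eta$ small. For (H3), note that the map is unchanged on $F_k$. On the new part of
the frozen set, Lemma~\ref{lem:crack}(d) lets us apply Lemma~\ref{lem:dyadic}, after increasing $N$ if necessary. It shows that
$\theta_{t'}=(1+o(1))\theta_t$ for all $t'\ge t$. The normalized derivative there is, up to a bounded scalar and signed permutations, the matrix
$\mathrm{diag}(2^p,-2^q)$ or its inverse. So it stays in $\cO_{L_1}$.

It remains to check (H2). Suppose that $\dist_{t_{k+1}}(z,z')\le1$, so that $\dist_t(z,z')\le2^{-n}$.
\begin{itemize}
\item If $\dist_t(z,F_k)<1/5$, nothing has changed at $z$ or $z'$, and the factor is at most $200$.
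\item If $1/5\le\dist_t(z,F_k)\le3/5$, then $\f_{k+1}=\f'$ near $z$ and $z'$. For large $n$, both $\chi_0$ and $D\f^r$ are nearly equal at the two points.
By \eqref{eq:smooth} and the second half of (H2) at time $t$, the factor is at most $300$. Such a point $z$ has $\dist_{t_{k+1}}(z,F_{k+1})>2$.
\item If $\dist_t(z,F_k)>3/5$, then $\f'$ is smooth near $z$, and the factor is at most $2$ away from the modifications. Near them,
Lemma~\ref{lem:crack}(c) gives a factor $5$ for a direct margin. For an inverse margin it gives a factor $5$ for the inverse matrices, and hence a
factor $5^3\le200$. \qedhere
\end{itemize}
\end{proof}

\subsection{The distortion stays bounded}

We now recover (H1). Assume that steps $0,\dots,k_*-1$ have been performed. Fix a point $z\notin F_{k_*}$ outside the finitely many exceptional null sets,
and abbreviate $\Phi^{(k)}:=\Phi(Y_k(z))$ and $g_k:=g_k(z)$. All indices below are at most $k_*$.

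A point close to the frozen set cannot be repaired, but it also suffers almost no drift.

\begin{lemma}\label{lem:sheltered}
If $l>k$ and $\dist_{t_l}(z,F_k)<1$, then $g_k=\dots=g_{l-1}=0$ and $\Phi^{(l)}\le\Phi^{(k)}+C_0$.
\end{lemma}

\begin{proof}
Choose $z'\in F_k$ with $\dist_{t_l}(z,z')<1$. At each of the times $t_k,\dots,t_{l-1}$, these two points are within distance $2^{-n}$. By
Lemma~\ref{lem:step}(iii), the map does not change near $z$ during these steps. The maps $\f_k,\dots,\f_{l-1}$ are $\Lambda$-Lipschitz at their respective
times, so \eqref{eq:slow} gives $\theta(z)=(1+o(1))\theta(z')$ at time $t_k$ and at time $t_{l-1}$. By (H3), $\theta(z')$ changes by a factor of at most $2$
between these times. Hence $Y_l(z)$ is a multiple of $Y_k(z)$ by a scalar in $[1/3,3]$, and Lemma~\ref{lem:potential}(e) applies.
\end{proof}

A point that stays away from the frozen set is repaired within one cycle of labels.

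\begin{lemma}\label{lem:exposed}
Suppose that $\Phi^{(k)}\ge\Phi_0$, and that $\dist_{t_l}(z,F_l)\ge1$ for $k\le l<k+J$. Then $g_k+\dots+g_{k+J-1}\ge T$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:potential}(c), some margin $\mu$ of $Y_k(z)$ is at least $3T+JC_0$. By Lemma~\ref{lem:step}(i), it is still at least $2T$ after the
smoothing in each of the $J$ steps.

Let $i$ and $j$ be integers nearest to $\sigma_{t_k}(z)$ and $\sigma_{t_k}(\f_k(z))$. During the $J$ steps, the image of $z$ moves a bounded $\dist_{t_k}$-distance. So by
\eqref{eq:time} and \eqref{eq:slow}, the quantity $\sigma_t-t$ changes by $o(1)$, both at $z$ and at its image. One of the steps, say step $l$, has the label formed by $\mu$
and the residues of $i-t_k$ and $j-t_k$. At that step $z\in E_{i+(l-k)n,\,j+(l-k)n}$. Hence $g_l=T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
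We must show that $\Phi^{(k_*)}\le\Phi_*$. Say that an index $k$ is {\em good} if $\Phi^{(k)}\le\Phi_0+JC_0$. The index $0$ is good. Let $k$ be the largest good index with
$k\le k_*$.

Let $k_1$ be the largest $l\in[k,k_*]$ with $\dist_{t_l}(z,F_k)<1$, or put $k_1:=k$ if there is none. By Lemma~\ref{lem:sheltered}, $\Phi^{(k_1)}\le\Phi^{(k)}+C_0$. If
$k_*\le k_1+J+1$, then Lemma~\ref{lem:step}(i) gives
\[
  \Phi^{(k_*)}\le\Phi^{(k)}+(J+2)C_0\le\Phi_*,
\]
as desired. Otherwise, we claim that $k':=k_1+J+1$ is good, contradicting the choice of $k$.

Suppose first that $g_{k_1}+\dots+g_{k_1+J}\ge T$. Then
\[
  \Phi^{(k')}\le\Phi^{(k)}+(J+2)C_0-T=\Phi^{(k)},
\]
so $k'$ is good.

Suppose instead that this sum is less than $T$. Together with Lemma~\ref{lem:sheltered}, this shows that none of $g_k,\dots,g_{k_1+J}$ equals $T$. Consider $l$ with
$k_1<l\le k_1+J$. We have $\dist_{t_l}(z,F_k)\ge1$ by the choice of $k_1$. By Lemma~\ref{lem:step}(ii) and \eqref{eq:slow}, the point $z$ is also at $\dist_{t_l}$-distance at least
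$1$ from everything frozen in steps $k,\dots,l-1$. So $\dist_{t_l}(z,F_l)\ge1$. Lemma~\ref{lem:exposed} now forces $\Phi^{(k_1+1)}<\Phi_0$, and thus
$\Phi^{(k')}\le\Phi_0+JC_0$. Again $k'$ is good.

Hence (H1) holds at time $t_{k_*}$, which closes the induction.
\end{proof}

\subsection{Opening the cracks}\label{sec:cracks}

We are left with Lemma~\ref{lem:crack}. We will flatten the first coordinate of $\f$ between closely spaced, nearly vertical curves, and let it make up the difference in thin
slivers along those curves. Near the edge of $E$ the slivers taper off. There the difference is made up halfway between the curves, at the cost of a bounded factor. This is how
the gain persists around the tips of the slivers.

\begin{proof}[Proof of Lemma~\ref{lem:crack}]
Write $\f=(f,g)$, so that $\nabla f=(a_1,a_2)$ and $\nabla g=(a_3,-a_4)$. Let $W$ be a small power of $2$, and then let $A$ be a large power of $2$. Call a quantity
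{\em negligible} if these choices make it smaller than any prescribed positive function of $\kappa,\delta,M$. For a number $x_0\in2^{-N}\Z$ to be chosen at the end, put
\[
  \xi(z):=x-x_0-f(z)/A,\qquad\text{so that}\quad\nabla\xi=(1,0)+O(M/A).
\]
Let $\tau(z)\in[-W/2,W/2)$ be the difference between $\xi(z)$ and the nearest multiple of $W$.

Choose smooth cutoffs $\alpha,\beta:\R^2\to[0,1]$ with gradients $O(1/\delta)$ as follows. The function $\beta$ equals $1$ within distance $\delta/20$ of $E$ and is supported within
distance $\delta/10$. The function $\alpha$ equals $1$ within distance $\delta/5$ of $E$ and is supported within distance $\delta/2$. In particular, $\beta\le\alpha$. Set
\[
  \lambda:=(1-\kappa)a_1,\qquad \omega:=\frac{W\lambda\beta}{2(A+\lambda)},\qquad
  K:=\{z\in\mathrm{supp}\,\beta:|\tau(z)|\le\omega(z)\},
\]
and let $\hat\tau:=\max\{-\omega,\min\{\tau,\omega\}\}$.

\medskip\noindent{\bf The first coordinate.}
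Fix a smooth, odd, $1$-periodic function $S$ with $S(s)=s$ for $|s|\le1/4$ and $-2\le S'\le1$. Let $R$ be the $1$-periodic function with $R(0)=0$ and $R(s)=s-\frac12-S(s)$ for
$0<s<1$. Then $R'=1-S'$ away from the integers, $R(s)=-\frac12\,\mathrm{sgn}(s)$ for $|s|\le1/4$, and $S(\frac12)=R(\frac12)=0$. Define
\[
  \tilde f:=\begin{cases}
     f-W\lambda\,\big(\alpha\,S(\xi/W)+\beta\,R(\xi/W)\big)&\text{outside }K,\\
     f+A\tau&\text{on }K.
  \end{cases}
\]
Where $|\tau|\le W/4$, both formulas read $\tilde f=f-\lambda\alpha\tau+(A+\lambda)\hat\tau$, so $\tilde f$ is locally Lipschitz. On $K$ we have $\tilde f=A(x-x_0-jW)$ for an integer $j$, which is
the form required in (d).

The terms in which a derivative falls on $\lambda$, $\alpha$, or $\beta$ carry a factor $W$. So almost everywhere outside $K$, up to negligible errors,
\[
  \partial_x\tilde f=\nu_0a_1,\qquad \partial_y\tilde f=a_2,\qquad\text{where}\quad
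  \nu_0:=1-(1-\kappa)\big(\beta+(\alpha-\beta)S'(\xi/W)\big).
\]
We have $\kappa\le\nu_0\le3$. Moreover, $\nu_0=\kappa$ where $\beta=1$, and also where $\alpha=1$ and $|\tau|\le W/4$. The latter set contains the $W/10$-neighborhood of $K$. Put
$\nu:=\min\{\nu_0,1\}$.

\medskip\noindent{\bf The second coordinate.}
The set $\{\tau=0\}\subseteq V$ is a disjoint union of arcs, each a graph over an interval of the $y$-axis with slope $O(M/A)$. Along such an arc, $g$ is a function $\gamma(y)$ whose derivative is
$-a_4$ up to a negligible error. We approximate $\gamma$ by a piecewise dyadic function $\Gamma$, of the kind that appears in Thompson's group \cite{CFP96}.

Take a grid of mesh $2^{-m_1}$ on the $y$-axis, and round the values of $\gamma$ at the grid points to multiples of $2^{-m_2}$. Here $m_1$ is large in terms of $W$, and $m_2$ is large in terms of
$m_1$. On a grid interval, the rounded values have a mean slope whose absolute value lies in $[2^q,2^{q+1})$ for some integer $q$. Let $\Gamma$ leave the left endpoint with slope $-2^q$ and arrive at
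the right endpoint with slope $-2^{q+1}$. Every piece of $\Gamma$ has the form required in (d), once $N$ is large. The quantity $|\Gamma-\gamma|/W$ is negligible, and $|\Gamma'|/a_4\in[0.49,2.01]$.

Consider $z\in\mathrm{supp}\,\alpha$ with $|\tau(z)|\le W/4$. The horizontal segment of length $W$ centered at $z$ meets exactly one of the arcs, at distance at least $\delta/4$ from the ends of that arc. Let
$\Gamma$ be the function attached to this arc, and let $\hat z$ be the point of the segment with $\tau(\hat z)=\hat\tau(z)$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-\frac18,\frac18]$ and
vanishes outside $(-\frac14,\frac14)$. Define
\[
  \tilde g(z):=g(z)+\alpha(z)\,\chi(\tau(z)/W)\,\big(\Gamma(y)-g(\hat z)\big)
\]
at such points, and $\tilde g:=g$ elsewhere. This function is locally Lipschitz. On $K$ we have $\hat z=z$ and $\alpha=\chi=1$, so $\tilde g=\Gamma(y)$ there.

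Almost everywhere outside $K$, we have $\hat\tau=\pm\omega$ locally, and both $\omega/W$ and $\nabla\omega$ are negligible. Hence $|\Gamma(y)-g(\hat z)|/W$ is negligible, and the gradient of $z\mapsto g(\hat z)$ is
$(0,-a_4)$ up to a negligible error. It follows that, up to negligible errors,
\[
  \partial_x\tilde g=a_3,\qquad -\partial_y\tilde g=(1-\alpha\chi)\,a_4+\alpha\chi\,|\Gamma'|.
\]

\medskip\noindent{\bf Conclusion.}
Put $\tilde\f:=(\tilde f,\tilde g)$. Since $|\tilde\f-\f|$ is negligible, (a) holds. We have verified (b) and (d), with $L$ depending only on $A$ and $M$. For (c), note that $\nu_0$ is at least $\kappa$ and is
locally $O(1/W)$-Lipschitz, while the $a_i$ are at least $1/M$ and are locally $O(M)$-Lipschitz. So if $w$ is small enough, the first three entries of $D\tilde\f$ vary by a few percent over distance $w$. The fourth
entry stays between $0.48\,a_4$ and $2.02\,a_4$, so it varies by a factor of at most $5$.

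None of these choices depends on $x_0$ or $\eta$. If $z_*\notin V$, then (e) is immediate. Otherwise, take $N$ large and choose $x_0\in2^{-N}\Z$ so that $\xi(z_*)/W$ is very close to $\frac12$ modulo $1$. Then $z_*$ is
at distance at least $W/4$ from $K$, and $\tilde g(z_*)=g(z_*)$. Since $S(\frac12)=R(\frac12)=0$, we also obtain $|\tilde f(z_*)-f(z_*)|\le\eta$. This gives (e) and completes the proof.
\end{proof}

\begin{thebibliography}{KMSX24}

\bibitem[Ben13]{Ben13}
I.~Benjamini. {\em Coarse geometry and randomness}. Lecture Notes in Mathematics 2100, Springer, 2013.

\bibitem[Ber88]{Ber88}
V.~N. Berestovskii. Homogeneous manifolds with an intrinsic metric.~I. {\em Sibirsk. Mat. Zh.}, 29(6):17--29, 1988.

\bibitem[BG21]{BG21}
I.~Benjamini and A.~Georgakopoulos. Triangulations of uniform subquadratic growth are quasi-trees. arXiv:2106.06443, 2021.

\bibitem[Bis01]{Bis01}
C.~J. Bishop. Bi-Lipschitz homogeneous curves in $\R^2$ are quasicircles. {\em Trans. Amer. Math. Soc.}, 353:2655--2663, 2001.

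\bibitem[BP11]{BP11}
I.~Benjamini and P.~Papasoglu. Growth and isoperimetric profile of planar graphs. {\em Proc. Amer. Math. Soc.}, 139:4105--4111, 2011.

\bibitem[BS96]{BS96}
I.~Benjamini and O.~Schramm. Harmonic functions on planar and almost planar graphs and manifolds, via circle packings.
{\em Invent. Math.}, 126:565--587, 1996.

\bibitem[CFP96]{CFP96}
J.~W. Cannon, W.~J. Floyd, and W.~R. Parry. Introductory notes on Richard Thompson's groups. {\em Enseign. Math.}, 42:215--256, 1996.

\bibitem[CT18]{CT18}
E.~Candellero and A.~Teixeira. Percolation and isoperimetry on roughly transitive graphs.
{\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 54:1819--1847, 2018.

\bibitem[EL20]{EL20}
F.~Ebrahimnejad and J.~R. Lee. On planar graphs of uniform polynomial growth. arXiv:2005.03139, 2020.

\bibitem[ELD26]{ELD26}
S.~Eriksson-Bique and E.~Le Donne. Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincar\'e inequality.
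arXiv:2610.17863, 2026.

\bibitem[ET00]{ET00}
G.~Elek and G.~Tardos. On roughly transitive amenable graphs and harmonic Dirichlet functions.
{\em Proc. Amer. Math. Soc.}, 128:2479--2485, 2000.

\bibitem[Gro81]{Gro81}
M.~Gromov. Groups of polynomial growth and expanding maps. {\em Publ. Math. IH\'ES}, 53:53--73, 1981.

\bibitem[KMSX24]{KMSX24}
B.~Kleiner, S.~M\"uller, L.~Sz\'ekelyhidi Jr., and X.~Xie. Sobolev mappings of Euclidean space and product structure. Preprint, 2024.

\bibitem[LD11a]{LD11a}
E.~Le Donne. Geodesic manifolds with a transitive subset of smooth biLipschitz maps. {\em Groups Geom. Dyn.}, 5:567--602, 2011.

\bibitem[LD11b]{LD11b}
E.~Le Donne. Doubling property for biLipschitz homogeneous geodesic surfaces. {\em J. Geom. Anal.}, 21:783--806, 2011.

\bibitem[LP16]{LP16}
R.~Lyons and Y.~Peres. {\em Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[M\v S03]{MS03}
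S.~M\"uller and V.~\v Sver\'ak. Convex integration for Lipschitz mappings and counterexamples to regularity.
{\em Ann. of Math.}, 157:715--742, 2003.

\bibitem[Nas54]{Nas54}
J.~Nash. $C^1$ isometric imbeddings. {\em Ann. of Math.}, 60:383--396, 1954.

\bibitem[Tro85]{Tro85}
V.~I. Trofimov. Graphs with polynomial growth. {\em Math. USSR-Sb.}, 51:405--417, 1985.

\end{thebibliography}

\end{document}
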